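\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\bc}{\mathbf c}
\newcommand{\br}{\mathbf r}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Universality of the Petaloid Law]{Universality of the Petaloid Law and of Brown Measures\\ under Finite Variance}
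\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P(z)=z^dI-\sum_{\ell<d}A_\ell z^\ell$, where each $A_\ell$ is a fixed noncommutative polynomial in finitely many, possibly correlated, $N\times N$ elliptic random matrices, no nontrivial linear combination of which is triangular. Assuming only that the entries are centered with finite variance, we prove that the distribution of the zeros of $\det P$ converges almost surely to a deterministic measure.

For elliptic coefficients we obtain the petaloid law of Shah and Zeng without their covariance condition, and with unequal variances allowed above and below the diagonal. For $d=1$ we obtain the Wigner case of a conjecture of Belinschi, \'Sniady and Speicher: the eigenvalue distribution of every polynomial in independent Wigner matrices converges almost surely to the corresponding Brown measure. The entries may be discrete.
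\end{abstract}

\maketitle

\section{Introduction}

The semicircle law and the circular law are universal in a strong sense. They hold almost surely for every centered entry distribution with finite variance, real or complex, continuous or discrete \cite{AGZ,TV}. This paper proves the same kind of universality for the polynomial eigenvalue problem. Given $N\times N$ matrices $A_0,\dots,A_{d-1}$, put
\begin{equation}\label{eq:P}
P(z)=z^dI-Q(z),\qquad Q(z)=\sum_{\ell=0}^{d-1}A_\ell z^\ell ,
\end{equation}
and let $\mu_P$ be the uniform probability measure on the $Nd$ zeros of $\det P$, counted with multiplicity.

Shah and Zeng \cite{SZ} found the limit of $\mu_P$, which they call the \emph{petaloid law}, when each $Q(z)$ is an elliptic matrix. Their proof applies the elliptic law of Nguyen and O'Rourke \cite{NO} at each $z$. It therefore needs a condition, called C1-P, on the full real covariance matrix of a pair of mirrored entries. This condition is restrictive. If $Q(z)$ is symmetric, it forces the correlation of $Q(z)$ to have modulus one. For $Q(z)=A_0+zA_1$ with independent GOE coefficients that modulus is $|1+z^2|/(1+|z|^2)$, so the condition fails at every nonreal $z$.

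Our main result, Theorem~\ref{thm:main}, removes the covariance condition. It also removes the requirement that the coefficients be elliptic: each $A_\ell$ may be any noncommutative polynomial in a nondegenerate family of jointly elliptic matrices. Under a finite variance assumption, $\mu_P$ converges almost surely to the Brown measure of the limiting companion matrix.

We draw three consequences. Corollary~\ref{cor:petal} is the explicit petaloid law for arbitrary covariances. Corollary~\ref{cor:ell} is the elliptic law for arbitrary complex entries, conjectured in \cite{NO}; we do not treat the deterministic low-rank perturbations that are also allowed there. Corollary~\ref{cor:wig} gives almost sure convergence to the Brown measure for every polynomial in independent Wigner matrices, or in independent i.i.d.\ matrices and their adjoints.

The difficulty is to bound $|\det P(z)|$ from below when the entries have no density. We factor this determinant into determinants of irreducible linear pencils $H$, and build each $H$ one block row and column at a time. If $H_n$ is the $n$th corner of $H$, we show that with high probability
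\begin{equation}\label{eq:idea}
|\det H_{n+1}|\ge N^{-O(1)}\,\|H_n^{-1}\|\,|\det H_n|.
\end{equation}
The determinant has limited room to grow, so some corner of almost full size is reasonably well conditioned. For a single $z$, our bound on the probability that \eqref{eq:idea} fails is not summable in $N$. However, the bounds for different generic values of $z$ multiply. By subharmonicity it is enough to succeed at one point out of many, and this gives almost sure convergence.

\subsection{Related work}
Belinschi, \'Sniady and Speicher \cite[Section 7]{BSS} conjectured Brown measure convergence for polynomials in independent Gaussian or Wigner matrices. Cook, Guionnet and Husson \cite{CGH} proved it for quadratic polynomials in Ginibre matrices, and Han \cite{Han1} treated all degrees, without adjoints. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} proved almost sure convergence for all polynomials in GUE matrices. They also proved convergence of the spectrum as a set, which we do not address.

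The closest result is due to Han \cite{Han2}. It gives convergence in probability for polynomials in independent Wigner matrices, or in i.i.d.\ matrices and their adjoints, when the entries have a bounded density and $2+\eps$ moments. Corollary~\ref{cor:wig} removes the density and the extra moment, and makes the convergence almost sure. In another direction, Han and Song \cite{HS} prove an elliptic law with variance profiles, assuming bounded densities and a mixed fourth moment.

Several ingredients below come from earlier work. The reduction to irreducible pencils, the pairing of a pencil with its transpose, and the use of a dimension count in a covering argument are from \cite{Han1,Han2}. Lemmas~\ref{lem:inv} and~\ref{lem:good} are versions of that circle of ideas which control a positive proportion of the coordinates, for several pencils at once. Studying approximate eigenvectors through their empirical laws follows \cite{BS}. Decoupling and exposure by corners were used for symmetric matrices in \cite{CTV}, and determinants are followed along a growing matrix in \cite{SSS}. Lemma~\ref{lem:sparse} is a compressible vector estimate as in \cite{RV}, Lemma~\ref{lem:wegner} combines arguments of \cite{ESY,TV}, and Lemma~\ref{lem:halasz} uses the method of Hal\'asz \cite{Hal}.

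\subsection{Notation and terminology}
We write $M_k=\C^{k\times k}$. The Euclidean norm of a vector or linear form is $|\cdot|$, and the operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. Positive constants $c,C$ may change from line to line and do not depend on $N$, which is always taken large. Convergence of measures is weak convergence.

For $v=(v_1,\dots,v_N)$ with entries in a fixed Euclidean space, put
\[
\|v\|_N^2=\frac1N\sum_j|v_j|^2,\qquad \|v\|_0=\frac1N\sum_j\min(1,|v_j|).
\]
Shorter vectors are padded with zeros. A \emph{sequence} $v$ is a choice of such a vector for infinitely many $N$. It is \emph{bounded} if $\sup\|v\|_N<\infty$, and \emph{null} if $\|v\|_0\to0$. Fixed linear maps act on $v$ entry by entry.

\section{Reduction to Irreducible Pencils}

The proof has four parts. This section defines the model and factors its determinant. Section~\ref{sec:kernel} studies vectors that a factor nearly annihilates. Section~\ref{sec:growth} uses them to prove \eqref{eq:idea}, and Section~\ref{sec:law} deduces the limit law.

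\subsection{Jointly elliptic matrices}

\begin{definition}[Jointly elliptic matrices]\label{def:ell}
Let $\zeta=(\xi_1,\xi_2)$ be a centered random vector in $\C^h\times\C^h$ with $\E|\zeta|^2<\infty$. Let $\{x_{ij}\}_{i,j\ge1}$ be an array of random vectors in $\C^h$ such that
\begin{enumerate}
\item the pairs $\zeta_{ij}=(x_{ij},x_{ji})$, $i<j$, are copies of $\zeta$;
\item the $x_{ii}$ are copies of a centered vector with finite variance;
\item all the $\zeta_{ij}$ and $x_{ii}$ are independent.
\end{enumerate}
The $N\times N$ matrices $X_1,\dots,X_h$ given by $(X_a)_{ij}=N^{-1/2}(x_{ij})_a$ are called \emph{jointly elliptic}. They are \emph{nondegenerate} if $\E\xi_1\xi_1^*$ and $\E\xi_2\xi_2^*$ are invertible, that is, if no nontrivial linear combination of them is almost surely triangular.
\end{definition}

\begin{definition}[Admissible polynomial matrices]\label{def:adm}
Let $P$ be as in \eqref{eq:P} with $A_\ell=p_\ell(X_1,\dots,X_h)$, where the $X_a$ are jointly elliptic and the $p_\ell$ are fixed noncommutative polynomials with complex coefficients. We call $P$ \emph{admissible} if at least one of the following holds.
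\begin{enumerate}
\item[(a)] The matrices $X_1,\dots,X_h$ are nondegenerate.
\item[(b)] Every $p_\ell$ has degree at most one, and neither $\sigma_1^2(z)=N\E|Q(z)_{12}|^2$ nor $\sigma_2^2(z)=N\E|Q(z)_{21}|^2$ vanishes identically.
\end{enumerate}
\end{definition}

In case (b) each $\sigma_i^2$ is a sum of squared moduli of polynomials, so it has finitely many zeros. We will often use that, almost surely, $\|X_a\|_F^2=O(N)$ and $\max_{i\le N}|x_{ii}|=o(\sqrt N)$.

A \emph{pencil} of size $k$ is a complex linear map $\phi:\C^h\to M_k$. For $n\le N$ it defines the $kn\times kn$ block matrix
\[
H_n^\phi=\big(\delta_{ij}I_k-N^{-1/2}\phi(x_{ij})\big)_{i,j\le n}.
\]
Up to the order of the indices, $H_N^\phi=I-\sum_a\phi(e_a)\otimes X_a$. The following fact is standard.

\begin{lemma}\label{lem:limit}
There are elements $\mathsf x_1,\dots,\mathsf x_h$ of a tracial von Neumann algebra $(\mathcal M,\tau)$, with joint $*$-distribution depending only on $\E\xi_1\xi_1^*$, $\E\xi_2\xi_2^*$ and $\E\xi_1\xi_2^\top$, such that the following holds. For each pencil $\phi$, the empirical singular value distribution of $H_N^\phi$ converges almost surely to the distribution of $|\mathsf h^\phi|$, where $\mathsf h^\phi=1-\sum_a\phi(e_a)\otimes\mathsf x_a$.
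\end{lemma}

\begin{proof}
For bounded entries this is the moment method; see \cite{AGZ,Shl}. The normalized trace of a word of length $r$ in the $X_a,X_a^*$ converges almost surely to a sum over noncrossing pairings. This sum is a polynomial in the entries of the three covariance matrices and their conjugates, and its modulus is at most $C^r$. The limit is a positive tracial functional, and the GNS construction gives the $\mathsf x_a$. In general, truncate and recenter the entries at a level $L$. As $L\to\infty$ the covariances converge, and hence so do the functionals. By the strong law, truncation changes each $X_a$ by a matrix of squared Frobenius norm $(o_{L\to\infty}(1)+o(1))N$. The Hoffman--Wielandt inequality finishes the proof.
\end{proof}

\subsection{Logarithmic potential}
For $\mathsf a\in M_k\otimes\mathcal M$, let $\cL(\mathsf a)=(\Tr\otimes\tau)\log|\mathsf a|\in[-\infty,\infty)$. This is the logarithm of the Fuglede--Kadison determinant. We use three facts from \cite{FK,Brown}. First, $\cL(\mathsf{ab})=\cL(\mathsf a)+\cL(\mathsf b)$. Second, the value of $\cL$ on a block triangular matrix is the sum of its values on the diagonal blocks. Third, $z\mapsto\cL(z-\mathsf a)$ is subharmonic, and $\frac1{2\pi k}\Delta\cL(z-\mathsf a)$ is a probability measure, the \emph{Brown measure} of $\mathsf a$.

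Let $\mathsf P(z)$ be $P(z)$ with $\mathsf x_a$ in place of $X_a$, and put
\begin{equation}\label{eq:u}
u_N(z)=\frac1N\log|\det P(z)|,\qquad u(z)=\cL(\mathsf P(z)),\qquad \mu_{\mathsf P}=\frac1{2\pi d}\Delta u .
\end{equation}
Then $\mu_P=\frac1{2\pi d}\Delta u_N$. Block elimination gives $u(z)=\cL(z-\mathsf c)$, where $\mathsf c\in M_d\otimes\mathcal M$ is the companion matrix of $\mathsf P$. So $\mu_{\mathsf P}$ is the Brown measure of $\mathsf c$.

\subsection{Irreducible pencils}
Let $\cZ\subset\C^h\times\C^h$ be the \emph{real} span of the support of $\zeta$. For a pencil $\phi$ and $y=(y',y'')\in\cZ$, write
\[
\alpha(y)=\phi(y'),\qquad\beta(y)=\phi(y'').
\]
For $i<j$, the $(i,j)$ and $(j,i)$ blocks of $H_n^\phi$ are $-N^{-1/2}\alpha(\zeta_{ij})$ and $-N^{-1/2}\beta(\zeta_{ij})$. Transposing $H_n^\phi$ replaces $(\alpha,\beta)$ by $(\beta^\top,\alpha^\top)$.

Consider the free complex algebra with two generators for each vector $y$ of a fixed basis of $\cZ$. Let $\varrho_\phi$ be its representation sending these generators to $\alpha(y),\beta(y)$, and let $\varrho_\phi^\top$ be the one sending them to $\beta(y)^\top,\alpha(y)^\top$.

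\begin{definition}
A pencil $\phi$ is \emph{irreducible} if $\alpha(\cZ)$ and $\beta(\cZ)$ have the same complex span $\mathcal A$, and the nonempty products of elements of $\mathcal A$ span $M_k$. Two irreducible pencils $\phi,\psi$ are \emph{related} if $\varrho_\psi$ is isomorphic to $\varrho_\phi$ or to $\varrho_\phi^\top$.
\end{definition}

Being related is an equivalence relation. If $\phi$ is irreducible, the matrices $\alpha(y)$ have no common kernel, and the products $\alpha(y)Z$ with $Z\in M_k$ span $M_k$. The same is true of $\beta$, $\alpha^\top$ and $\beta^\top$.

Let $P_n$ be $P$ with each $X_a$ replaced by its upper left $n\times n$ corner.

\begin{lemma}\label{lem:factor}
Let $P$ be admissible and $q(z)=z^d-\sum_\ell p_\ell(0)z^\ell$. There is an integer $K\ge1$ such that, for all but finitely many $z$, we have $q(z)\ne0$ and there is a list $\Phi(z)$ of irreducible pencils of total size at most $K$ with
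\begin{equation}\label{eq:factor}
\det P_n(z)=q(z)^n\prod_{\phi\in\Phi(z)}\det H_n^\phi,\qquad
u(z)=\log|q(z)|+\sum_{\phi\in\Phi(z)}\cL(\mathsf h^\phi).
\end{equation}
A given irreducible pencil is related to a member of $\Phi(z)$ for only finitely many $z$.
\end{lemma}

\begin{proof}
Write $P(z)=q(z)(I-\sum_wc_w(z)X_w)$, where $w$ runs over nonempty words of length at most $r$ and $X_w$ is the corresponding product. Each $c_w$ is a rational function vanishing at infinity. Index $\C^K$ by the words of length less than $r$, including the empty word $\emptyset$. In terms of matrix units, set
\[
\phi_z(e_a)=\sum_{|w|<r-1}E_{aw,w}+\sum_{|w|<r}c_{aw}(z)E_{\emptyset,w}.
\]
In $I-\sum_a\phi_z(e_a)\otimes X_a$, the block indexed by nonempty words is unitriangular, and its Schur complement is $P(z)/q(z)$. The same holds for the corners and for the $\mathsf x_a$.

In case (a), choose a basis in which $\phi_z(\C^h)$ is block triangular and no diagonal block has a nontrivial invariant subspace. Let $\Phi(z)$ list the nonzero diagonal blocks. They are irreducible pencils by nondegeneracy and Burnside's theorem. In case (b), take $r=K=1$. Then $\phi_z$ is itself irreducible whenever $\sigma_1(z)\sigma_2(z)\ne0$. This proves \eqref{eq:factor}.

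Let $\psi$ be irreducible and let $\varrho$ be $\varrho_\psi$ or $\varrho_\psi^\top$. Choose an element $f$ of the free algebra, without constant term, such that $\varrho(f)=I$. If $\varrho\cong\varrho_\phi$ for some $\phi\in\Phi(z)$, then $\det(I-\varrho_{\phi_z}(f))=0$. This determinant is rational in $z$. It tends to $1$ at infinity, because $\phi_\infty$ is strictly triangular. So it has finitely many zeros.
\end{proof}

\section{Approximate Kernel Vectors}\label{sec:kernel}

\subsection{Invariance}\label{sec:inv}
In this subsection $\alpha,\beta:\cZ\to\R^{m\times m}$ are arbitrary real linear maps. We will apply the results to direct sums of pencils, viewed over $\R$. Define $Y=Y^++Y^-$ on $(\R^m)^N$ by
\[
(Y^+v)_i=\frac1{\sqrt N}\sum_{j>i}\alpha(\zeta_{ij})v_j,\qquad
(Y^-v)_i=\frac1{\sqrt N}\sum_{j<i}\beta(\zeta_{ji})v_j .
\]
The norm of $Y$ may be unbounded, and the first lemma is a substitute for a norm bound.

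\begin{lemma}\label{lem:bdd}
For each $\theta>0$ there is $L$ such that, with probability at least $1-e^{-cN}$, every $v$ satisfies $|(Y^+v)_i|+|(Y^-v)_i|\le L\|v\|_N$ for all but $\theta N$ indices $i$.
\end{lemma}

\begin{proof}
Taking coordinates, it suffices to treat a real $N\times N$ matrix $B$ with independent centered entries of variance at most $C/N$. Let
\[
F=\sup_{\|v\|_N\le1}\frac1N\sum_i\min(1,|(Bv)_i|/L).
\]
Let $B_i$ be the rows of $B$ and let $\epsilon_i$ be independent signs. Symmetrization and contraction give
\[
\E F\le\frac CL+\frac{C}{L\sqrt N}\,\E\Big|\sum_i\epsilon_iB_i\Big|\le\frac CL .
\]
Changing one row changes $F$ by at most $1/N$. For large $L$, the bounded differences inequality gives $\Pr(F>\theta)\le e^{-cN}$.
\end{proof}

We use the following observation twice.
\begin{enumerate}
\item[$(\star)$] Let $\mathcal E_N(\eps)$ be events. Suppose that for every deterministic sequence $\eps_N\to0$ we have $\Pr(\mathcal E_N(\eps_N))\le N^{-2}$ for large $N$. Then for some fixed $\eps>0$, almost surely only finitely many $\mathcal E_N(\eps)$ occur.
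\end{enumerate}
Indeed, otherwise the Borel--Cantelli lemma gives $N_1<N_2<\cdots$ with $\Pr(\mathcal E_{N_r}(1/r))>N_r^{-2}$, contrary to the hypothesis.

\begin{lemma}\label{lem:sparse}
Suppose that neither $\alpha(\cZ)$ nor $\beta(\cZ)$ has a nonzero common kernel. Almost surely, every sequence $v$ for which $v$ and $Yv$ are null satisfies $\|v\|_N\to0$.
\end{lemma}

\begin{proof}
By scaling and $(\star)$, it suffices to bound the probability that some $v$ has $\|v\|_N=1$ and $\|v\|_0,\|Yv\|_0\le\eps_N$. The set $J=\{j:|v_j|>1\}$ has at most $\eps_NN$ elements, and $\|v1_{J^c}\|_N^2\le\eps_N$. So for fixed $\delta>0$ we have $\|v-b\|_N\le\delta$ for some $b$ in a deterministic family of $e^{o(N)}$ vectors, each with $\|b\|_N=1$ and support of size $o(N)$.

Fix $b$. The vectors $(Yb)_i$ with $i\notin\supp b$ are independent and have bounded second moments. By the Marcinkiewicz--Zygmund and Minkowski inequalities and the hypothesis,
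\[
\E|(Yb)_i|\ge c\Big(\sum_j(\E|Y_{ij}b_j|)^2\Big)^{1/2}\ge c'.
\]
The Paley--Zygmund and Chernoff inequalities give $c_1\in(0,1)$, independent of $\delta$, such that with probability $1-e^{-cN}$ every $b$ in the family has $|(Yb)_i|\ge c_1$ for at least $c_1N$ indices. Apply Lemma~\ref{lem:bdd} to $v-b$ with $\theta=c_1/2$, and take $\delta=c_1/(2L)$. Then $\|Yv\|_0\ge c_1^2/4>\eps_N$.
\end{proof}

The next lemma allows a nilpotent diagonal term, which is needed only in Lemma~\ref{lem:good}. Let $D:\C^h\to\R^{m\times m}$ be real linear with $D(x)^2=0$ for all $x$. Call a bounded sequence $v$ an \emph{approximate solution} if its residual
\begin{equation}\label{eq:res}
\big((I-D(x_{ii}))v_i-(Yv)_i\big)_{i\le N}
\end{equation}
is null.

\begin{lemma}\label{lem:inv}
Almost surely the following holds for every approximate solution $v$ and every linear functional $\lambda$ on $\R^m$. If $\lambda v$ is null, then so are $\lambda\alpha(y)v$, $\lambda\beta(y)v$ and $\lambda D(x)\alpha(y)v$, for all $y\in\cZ$ and $x\in\supp x_{11}$.
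\end{lemma}

\begin{proof}
We may assume $\|v\|_N\le1$. The measures $\Theta_v=\frac1N\sum_j\delta_{(j/N,v_j)}$ are tight. Each limit is the law $\Theta$ of a pair $(\mathsf s,\mathsf v)$ with $\mathsf s$ uniform on $[0,1]$. For such a law, let $V$ be the span of the support of $\mathsf v$. Then $\lambda v$ is null exactly when $\lambda V=0$ for every limit law.

Put $M(x)=I+D(x)=(I-D(x))^{-1}$. Call $\Theta$ \emph{bad} if $V$ is not invariant under some $M(x)\alpha(y)$ or $M(x)\beta(y)$ with $x\in\supp x_{11}$ and $y\in\cZ$. Since $\E M(x_{11})=I$, for any other law $V$ is invariant under $\alpha(y)$, $\beta(y)$ and $D(x)\alpha(y)$. So we must exclude bad limits.

Fix a bad $\Theta$, a metric for weak convergence, and $\eps_N\to0$. Let $\mathcal V$ be the deterministic set of $v$ with $\|v\|_N\le1$ and $\dist(\Theta_v,\Theta)\le\eps_N$. We show that
\begin{equation}\label{eq:goal}
\Pr\big(\text{some $v\in\mathcal V$ has residual of $\|\cdot\|_0$-size at most }\eps_N\big)\le e^{-cN}.
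\end{equation}
By $(\star)$, each bad law then has a neighborhood which almost surely contains no limit law of an approximate solution. Countably many of these neighborhoods cover all bad laws, so \eqref{eq:goal} proves the lemma.

\emph{Step 1: the subspaces.} Let $V^+(s)$ and $V^-(s)$ be the smallest subspaces containing $\mathsf v$ almost surely on $\{\mathsf s>s\}$ and $\{\mathsf s<s\}$. They are monotone in $s$. So there is a partition $0=s_0<\dots<s_r=1$, with $r\le2m+1$, such that they have constant values $V_l^\pm$ on each interval $(s_{l-1},s_l)$. Almost surely $\mathsf v\in V_l^+$ on $\{\mathsf s>s_{l-1}\}$ and $\mathsf v\in V_l^-$ on $\{\mathsf s<s_l\}$. In particular $V_1^+=V_r^-=V$. For $i/N\in(s_{l-1},s_l]$, put
\[
S_i=\operatorname{span}\big(\alpha(\cZ)V_l^+\cup\beta(\cZ)V_l^-\big),\qquad M_i=M(x_{ii}),\qquad V_i=V\cap M_iS_i .
\]
Always $\dim V_i\le\dim S_i$. Since $\Theta$ is bad, on the first or the last interval the open condition $M_iS_i\not\subset V$ has positive probability. So there is $\kappa>0$ such that, with probability $1-e^{-cN}$,
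\begin{equation}\label{eq:gap}
\sum_i(\dim S_i-\dim V_i)\ge\kappa N.
\end{equation}
We will choose $\theta$ small and then $\delta$ small. Below, $C_m$ depends only on $m$, while $c$ and $C$ may depend on $\theta$ but not on $\delta$. With probability $1-e^{-cN}$, all but $\theta N$ indices satisfy
\begin{equation}\label{eq:angle}
\|D(x_{ii})\|\le C,\qquad \dist(p,V_i)\le C\dist(p,M_iS_i)\quad\text{for all }p\in V,
\end{equation}
because the best constants are finite for each value of $x_{ii}$. Condition on a diagonal with these properties.

\emph{Step 2: rounding.} For $v\in\mathcal V$ let $J=\{j:|v_j|>L_N\}$. If $L_N\to\infty$ slowly enough, then $|J|=o(N)$ and, uniformly on $\mathcal V$,
\[
\sum_{j\notin J,\ j>s_{l-1}N}\dist(v_j,V_l^+)^2+\sum_{j\notin J,\ j<s_lN}\dist(v_j,V_l^-)^2=o(N)\qquad(1\le l\le r).
\]
Choose $b$ supported on $J$, from a fixed net, with $\|v1_J-b\|_N\le\delta$. There are $e^{o(N)}$ possible pairs $(J,b)$. Let $\mathbb L$ be a cubic lattice of mesh $\delta$ in $V$. Put $a_j=0$ for $j\in J$, and otherwise let $a_j$ be a point of $\mathbb L$ nearest to $v_j$. Then $\|a\|_N\le2$ and $\|v-a-b\|_N\le C_m\delta$. Moreover $(a_j)_{j>s_{l-1}N}$ differs from a $V_l^+$-valued vector by an error of norm $\|\cdot\|_N$ at most $C_m\delta$, and likewise for $V_l^-$.

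Suppose that $v$ has a small residual as in \eqref{eq:goal}. On the event of Lemma~\ref{lem:bdd}, apply that lemma to $v-a-b$ and to these $2r$ errors. We obtain a set $\cI\subset J^c$ of at least $(1-C_m\theta)N$ indices, on which \eqref{eq:angle} holds, $i/N$ is more than $\theta$ away from every $s_l$, and
\begin{align}
\dist\big(a_i-M_i(Yb)_i,\ M_iS_i\big)&\le C\delta,\label{eq:count}\\
\big|M_i^{-1}a_i-(Ya)_i-(Yb)_i\big|&\le C\delta.\label{eq:ball}
\end{align}
Fix $(J,b,\cI)$ and condition on all $\zeta_{ij}$ with an index in $J$. This determines $Yb$.

\emph{Step 3: counting.} For $i\in\cI$, \eqref{eq:angle} and \eqref{eq:count} confine $a_i$ to the $C\delta$-neighborhood of a translate of $V_i$. The sum of $e^{-|p|^2}$ over the points $p\in\mathbb L$ of this neighborhood is at most $C\delta^{-\dim V_i}$. The sum over all of $\mathbb L$ is at most $C\delta^{-m}$. Since $1\le e^{4N}\prod_ie^{-|a_i|^2}$, the number of possible $a$ is at most
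\[
C^N\delta^{-\sum_i\dim V_i-C_m\theta N}.
\]

\emph{Step 4: probability.} Fix one such $a$ and a vector $v\in\mathcal V$ that produces $(J,a)$. For each $l$, choose finitely many points of $\supp\Theta$ with first coordinate greater than $s_l-\theta$ whose second coordinates span $V_l^+$. Likewise choose points with first coordinate less than $s_{l-1}+\theta$ whose second coordinates span $V_l^-$. A small fixed neighborhood of each chosen point contains at least $cN$ of the points $(j/N,v_j)$. Take $\lfloor c'N\rfloor$ such indices from each neighborhood, to form a set $U\subset J^c$ with $|U|\le\theta N$.

Condition on everything except the $\zeta_{ij}$ joining $U$ to $\cI\setminus U$. The sums $\sum_{j\in U}Y_{ij}a_j$, for $i\in\cI\setminus U$, are independent. If the neighborhoods and $\delta$ are small, the projection of the $i$th sum to $S_i$ has covariance at least $cI$, by the definition of $S_i$. The vectors $a_j$, $j\in U$, are uniformly bounded. Lindeberg's theorem therefore bounds the conditional probability of \eqref{eq:ball} by $C\delta^{\dim S_i}$, uniformly in $i$ and $a$, once $N$ is large. So \eqref{eq:ball} holds on all of $\cI$ with probability at most $C^N\delta^{\sum_i\dim S_i-C_m\theta N}$.

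Sum over $a$ and over the $2^Ne^{o(N)}$ triples $(J,b,\cI)$. By \eqref{eq:gap}, the total is at most $(C\delta^{\kappa-C_m\theta})^N$. Taking $\theta<\kappa/(2C_m)$ and then $\delta$ small proves \eqref{eq:goal}.
\end{proof}

For complex systems we apply the lemma to the real and imaginary parts of $\lambda$. Thus the complex functionals $\lambda$ with $\lambda v$ null form a space closed under right multiplication by the complex algebra generated by $\alpha(\cZ)$ and $\beta(\cZ)$.

\subsection{Small singular values}
Let $\cN_n(\eta)$ be the number of singular values of $H_n^\phi$ in $[0,\eta]$.

\begin{lemma}\label{lem:wegner}
Let $\phi$ be irreducible. Almost surely there is $C$ such that, for all large $N$,
\[
\cN_n(\eta)\le C(N\eta+\log^2N)\qquad\text{for all }\eta\ge0\text{ and }N-\sqrt N\le n\le N.
\]
In particular, by Lemma~\ref{lem:limit}, $\cL(\mathsf h^\phi)$ is finite.
\end{lemma}

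\begin{proof}
Let $H'$ be $H=H_n^\phi$ with its $i$th block row and column deleted, and let $A$ run over a basis of $\mathcal A$. Almost surely there is a rational $\eps>0$ such that, for large $N$, all such $n,i$, and all unit vectors $v$ and $\ell$,
\begin{equation}\label{eq:nondeg}
|H'v|\le\eps\quad\Longrightarrow\quad\sum_j\sum_A|\ell^\top Av_j|^2\ge\eps .
\end{equation}
Otherwise we obtain an approximate solution $\sqrt Nv$, with $D=0$, and a limit $\ell$ for which every $\ell^\top A\sqrt Nv$ is null. Some $\ell^\top A$ is nonzero, so $\sqrt Nv$ is null by Lemma~\ref{lem:inv} and irreducibility. This contradicts Lemma~\ref{lem:sparse}. The same statement holds for $H'^\top$ and $\mathcal A^\top$. As there are countably many $\eps$, we fix one in the estimates below.

By monotonicity it suffices to treat dyadic $\eta\in[1/N,\eps]$. Let $\Pi$ and $\Pi'$ project onto the right and left singular vectors of $H'$ with singular value at most $\eta$. Their common rank $r$ is at least $\cN_n(\eta)-k$. Let $\br$ and $\bc$ be the deleted block row and column, without their diagonal block. Condition on $H'$, and suppose that it satisfies \eqref{eq:nondeg} and its transposed version. We claim that, outside an event of probability $N^Ce^{-cr}$, the bound $\|H\|\le N$ implies
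\begin{equation}\label{eq:proj}
\br\Pi\br^*\succeq\frac{cr}NI,\qquad \bc^*\Pi'\bc\succeq\frac{cr}NI .
\end{equation}

Fix a unit vector $\ell$. Then $f=\sqrt N|\ell^\top\br\Pi|$ is a convex $C$-Lipschitz function of $(x_{ij})_{j\ne i}$. Put $w_j=\sum_v\sum_A|\ell^\top Av_j|^2$, where $v$ runs over an orthonormal basis of the range of $\Pi$. We have $w_j\le C$ and $\sum_jw_j\ge\eps r$. For a large constant $L$, condition on the set $U=\{j:|x_{ij}|\le L\}$ and on the $x_{ij}$ with $j\notin U$. With probability $1-e^{-cr}$ we have $\sum_{j\in U}w_j\ge\eps r/2$. For $j\in U$ the conditional covariance of $\phi(x_{ij})$ is nondegenerate on $\mathcal A$, so the conditional mean of $f^2$ is at least $cr$. Talagrand's inequality for convex Lipschitz functions of independent bounded vectors gives $f^2\ge c'r$ with probability $1-Ce^{-cr}$. A net of polynomial size for $\ell$ gives the first half of \eqref{eq:proj}, and transposing gives the second.

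By the Borel--Cantelli lemma, for large $N$, \eqref{eq:proj} holds for every $i$ whenever $\cN:=\cN_n(\eta)\ge\log^2N$. Let $\mathcal G$ and $\mathcal G'$ be the resolvents at $\mathrm i\eta$ of $\left(\begin{smallmatrix}0&H\\H^*&0\end{smallmatrix}\right)$ and of the same matrix formed from $H'$. Then $\Im\mathcal G'\succeq(\Pi'\oplus\Pi)/(2\eta)$. By the Schur complement formula, the $i$th diagonal $2k\times2k$ block of $\mathcal G$ satisfies
\[
-\Im\big(\mathcal G_{ii}^{-1}\big)\succeq\frac1{2\eta}\big(\br\Pi\br^*\oplus\bc^*\Pi'\bc\big)\succeq\frac{c\,\cN}{N\eta}I .
\]
Hence $\cN/\eta\le\Im\Tr\mathcal G\le CN^2\eta/\cN$, which gives $\cN\le CN\eta$.
\end{proof}

\section{Growth of the Determinant}\label{sec:growth}

Throughout this section $\phi_1,\dots,\phi_T$ are pairwise unrelated irreducible pencils, each of size at most $K$, and $\gamma=4^{-K-2}$. We drop the index $t$ when discussing one of them.

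\subsection{Linear forms}
Let $H=H_n^\phi$. A \emph{pair} at level $n$ consists of block columns $v,w\in M_k^n$ such that $Hv$ and $H^\top w$ each have at most $N^{2/3}$ nonzero blocks. It defines real linear maps $\Lambda_j:\cZ\to\C$ by
\begin{equation}\label{eq:Lambda}
\Lambda_j(y)=\Tr(\beta(y)v_j)+\Tr(\alpha(y)^\top w_j).
\end{equation}
The two terms may cancel when $\varrho_\phi\cong\varrho_\phi^\top$. In that case fix an invertible $\Omega\in M_k$ with $\beta^\top=\Omega\alpha\Omega^{-1}$ and $\alpha^\top=\Omega\beta\Omega^{-1}$, and put
\[
w_j'=\Omega^{-1}w_j\Omega,\qquad\chi(x)=\phi(x)-\Omega^{-1}\phi(x)^\top\Omega .
\]
With $\Omega$ acting on each block, we then have
\begin{equation}\label{eq:sym}
\Lambda_j(y)=\Tr\big(\beta(y)(v_j+w_j')\big),\qquad
\Omega^{-1}H^\top\Omega=H+N^{-1/2}\operatorname{diag}(\chi(x_{ii})).
\end{equation}
Define the \emph{size} of the pair by $[v,w]=\|(\tilde v,\tilde w)\|_N$, where
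\[
(\tilde v,\tilde w)=\begin{cases}
(v,\ w)&\text{if }\varrho_\phi\not\cong\varrho_\phi^\top\quad\text{(type I)},\\
(v+w',\ 0)&\text{if }\varrho_\phi\cong\varrho_\phi^\top\text{ and }\chi(x_{11})=0\text{ almost surely}\quad\text{(type II)},\\
(v+w',\ N^{-1/2}w')&\text{otherwise}\quad\text{(type III)}.
\end{cases}
\]
In every type, $\frac1N\sum_j|\Lambda_j|^2\le C[v,w]^2$.

Call level $n$ \emph{$\eps$-good} if $\|H_n^{\phi_t}\|\le N$ for all $t$ and, for every choice of a pair $(v_t,w_t)$ for each $\phi_t$,
\begin{equation}\label{eq:good}
\Big|\sum_t\Lambda_{t,j}\Big|\ge\eps\max_t\,[v_t,w_t]\qquad\text{for at least $\eps N$ indices }j\le n.
\end{equation}
This event belongs to the $\sigma$-field $\mathcal F_n$ generated by the $x_{ij}$ with $i,j\le n$.

\begin{lemma}\label{lem:good}
Almost surely there is $\eps>0$ such that, for all large $N$, every level $n\in[N-\sqrt N,N]$ is $\eps$-good.
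\end{lemma}

\begin{proof}
Otherwise there is a sequence of choices with $\max_t[v_t,w_t]=1$ for which $(\sum_t\Lambda_{t,j}(y))_j$ is null for every $y\in\cZ$. Stack all the $\tilde v_t,\tilde w_t$ into one bounded sequence $\mathbf v$.

Consider the direct sum system in which $\varrho_{\phi_t}^\top$ acts on $\tilde w_t$ in type I, and $\varrho_{\phi_t}$ acts on every other component with index $t$, always by left multiplication. Let $D(x)$ send $(\tilde v_t,\tilde w_t)$ to $(-\chi_t(x)\tilde w_t,0)$ in type III, and to zero otherwise. Then $\mathbf v$ is an approximate solution. In type I this is the definition of a pair. In types II and III, \eqref{eq:sym} gives $(H\tilde v)_i=-\chi(x_{ii})\tilde w_i$ and $(H\tilde w)_i=-N^{-1/2}\chi(x_{ii})\tilde w_i$ for all but $o(N)$ indices, as required.

The representations $\varrho_{\phi_t}$, together with the $\varrho_{\phi_t}^\top$ of type I, are irreducible and pairwise nonisomorphic. By the Jacobson density theorem, some element of the free algebra acts as any prescribed matrix $Z$ in one of them and as zero in the others. By Lemma~\ref{lem:inv}, each $\Tr(\beta_t(y)Z\tilde v_t)$ is null, and in type I so is each $\Tr(\alpha_t(y)^\top Z\tilde w_t)$. Hence every $\tilde v_t$ is null, and so is $\tilde w_t$ in type I.

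In type III, apply Lemma~\ref{lem:inv} to the entries of $\tilde v_t$, first with $D(x)\alpha(y)$ and then with $Z$. It shows that $\chi_t(x)\alpha_t(y)Z\tilde w_t$ is null for all $x\in\supp x_{11}$, $y$ and $Z$. Since some such $\chi_t(x)$ is nonzero, $\tilde w_t$ is null here too.

Thus $\mathbf v$ is null. So is $Y\mathbf v$, by \eqref{eq:res} and the tightness of the empirical law of the $x_{ii}$. This contradicts Lemma~\ref{lem:sparse}.
\end{proof}

\begin{lemma}\label{lem:halasz}
Suppose level $n$ is $\eps$-good, and fix pairs of nonzero size for the indices $t$ in a set $\cT$. Let $J\subset[n]$ have at most $N^{2/3}$ elements. For $j\notin J$ let $y_j$ be independent, each a difference of two independent copies of $\zeta$ with probability $p\ge N^{-1/2}$, and zero otherwise. Then, with $C$ independent of the pairs,
\[
\Pr\Big(\Big|\sum_{j\notin J}\Lambda_{t,j}(y_j)\Big|\le[v_t,w_t]\text{ for all }t\in\cT\Big)\le CN^{-|\cT|/4}.
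\]
\end{lemma}

\begin{proof}
Scale each pair to have size one. For a large constant $L$, the set $J'$ of $j\notin J$ with $\max_t|\Lambda_{t,j}|\le L$ omits at most $\eps N/2$ indices of $[n]$. Define a real quadratic form on $\C^{\cT}$ by
\[
\mathfrak q(\omega)=\frac1N\sum_{j\in J'}\Big|\Re\sum_t\omega_t\Lambda_{t,j}\Big|^2 .
\]
Apply \eqref{eq:good} to the pairs multiplied by $\omega_t$, with zero pairs outside $\cT$. This gives $\mathfrak q(\omega)+\mathfrak q(\mathrm i\omega)\ge2c_1|\omega|^2$ for some $c_1>0$. The span of the eigenvectors of $\mathfrak q$ with eigenvalue below $c_1$ therefore contains no complex line, so its real dimension is at most $|\cT|$. Hence at least $|\cT|$ eigenvalues are at least $c_1$.

The covariance of $\zeta$ is nondegenerate on $\cZ$. By Taylor expansion, the characteristic function of $(\sum_j\Lambda_{t,j}(y_j))_t$ has modulus at most $\exp(-cpN\mathfrak q(\omega))$ on a small fixed ball $|\omega|\le c$. Esseen's inequality bounds the probability by a constant times the integral of this function over the ball, which is $O((pN)^{-|\cT|/2})$.
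\end{proof}

\subsection{Adding a row and a column}
Let $\mathcal B_{t,n}$ be the event that $H_n^{\phi_t}$ is invertible and
\[
|\det H_{n+1}^{\phi_t}|<N^{-6K}\,\|(H_n^{\phi_t})^{-1}\|\,|\det H_n^{\phi_t}| .
\]

\begin{lemma}\label{lem:step}
Let $n<N$ and $\cT\subset[T]$. On the event that level $n$ is $\eps$-good,
\[
\Pr\Big(\bigcap_{t\in\cT}\mathcal B_{t,n}\ \Big|\ \mathcal F_n\Big)\le CN^{-4\gamma|\cT|}.
\]
\end{lemma}

\begin{proof}
Condition also on $x_{n+1,n+1}$, and call the resulting probability $p_*$. We may assume that $G=H_n^{-1}$ exists for each $t\in\cT$. For $y\in\cZ^n$, let $\bc(y)$ be the block column with blocks $\alpha(y_j)$ and $\br(y)$ the block row with blocks $\beta(y_j)$. With $\boldsymbol\zeta=(\zeta_{j,n+1})_{j\le n}$,
\[
\frac{\det H_{n+1}}{\det H_n}=W(\boldsymbol\zeta):=\det\Big(I-N^{-1/2}\phi(x_{n+1,n+1})-N^{-1}\br(\boldsymbol\zeta)G\bc(\boldsymbol\zeta)\Big).
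\]
Let $E_r(Z)$ be the sum of the principal $r\times r$ minors of $Z\in M_k$. For $1\le r\le k$, let $F_r(y^1,\dots,y^{2r})$ be the derivative of $y\mapsto E_r(\br(y)G\bc(y))$ in the directions $y^1,\dots,y^{2r}$. Explicitly,
\begin{equation}\label{eq:F}
F_r=\sum_{\mathcal P}\mathrm d^rE_r\big[\Gamma_{ab}:\{a,b\}\in\mathcal P\big],\qquad
\Gamma_{ab}=\br(y^a)G\bc(y^b)+\br(y^b)G\bc(y^a),
\end{equation}
where $\mathcal P$ runs over the pairings of $[2r]$ and $\mathrm d^rE_r$ is the constant $r$th differential. The polynomial $W$ has degree at most $2k$, so its iterated difference with steps $y^1,\dots,y^{2k}$ equals $(-N)^{-k}F_k$.

\emph{Step 1: decoupling.} Independently place each $j\le n$ in one of the sets $J_1,\dots,J_{2K}$, with probability $N^{-1/2}$ for each, and otherwise in none. Let $\boldsymbol\zeta'$ be an independent copy of $\boldsymbol\zeta$ and put $y^a=(\boldsymbol\zeta'-\boldsymbol\zeta)1_{J_a}$. Apply the Cauchy--Schwarz inequality once for each $J_a$. With probability at least $p_*^{4^K}$, all the points $\boldsymbol\zeta+\sum_{a\in S}y^a$, $S\subset[2K]$, satisfy $|W|<N^{-6K}\|G\|$ for every $t\in\cT$. In that case
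\begin{equation}\label{eq:small}
|F_k|\le4^kN^{k-6K}\|G\|<N^{-4k}\|G\|\qquad\text{for every }t\in\cT.
\end{equation}
It remains to show that \eqref{eq:small} has probability at most $CN^{-|\cT|/4}$.

Outside an event of probability $Ce^{-c\sqrt N}$, for all $a$ and $t$ we have
\begin{equation}\label{eq:typ}
|J_a|\le2\sqrt N,\qquad\bc(y^a)^*\bc(y^a)\succeq I .
\end{equation}
For the second bound, note that $\E\,\alpha(\zeta)^*\alpha(\zeta)$ is positive definite, discard the summands with $|y_j^a|$ above a large constant, and apply Bernstein's inequality to each entry.

\emph{Step 2: a chain of linear forms.} For each $t$ we define tests numbered $0,\dots,k$. Each test has a vector $y^a$ and a pair $(v,w)$ determined by $y^1,\dots,y^{a-1}$. It \emph{succeeds} if $|\sum_j\Lambda_j(y_j^a)|\ge[v,w]$.

Test $0$ uses $y^1$. Let $e$ be the coordinate vector selecting the longest row of $G$, and take $v=0$ and $w=G^\top e\,e_1^\top$ with $e_1\in\C^k$. Then $\sum_j\Lambda_j(y_j^1)=e^\top G\bc(y^1)e_1$. In every type, $[v,w]\ge cN^{-1}\|w\|_F\ge N^{-2}\|G\|$. So success implies
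\begin{equation}\label{eq:test0}
\|G\bc(y^1)\|_F\ge N^{-2}\|G\|.
\end{equation}

Test $r\ge1$ uses $y^{2r}$. Grouping the pairings in \eqref{eq:F} by the partner of $2r$ gives $F_r=\sum_{a<2r}\Tr(B_a\Gamma_{a,2r})$, where the $B_a\in M_k$ depend only on $y^1,\dots,y^{2r-1}$. For $r=1$ we have $B_1=I$. The derivative of $E_r$ in the direction $I$ is $(k-r+1)E_{r-1}$, so for $r\ge2$,
\begin{equation}\label{eq:trace}
\Tr B_{2r-1}=(k-r+1)F_{r-1}.
\end{equation}
Take
\[
v=G\sum_{a<2r}\bc(y^a)B_a,\qquad w=G^\top\sum_{a<2r}\br(y^a)^\top B_a^\top .
\]
This is a pair when $|J_a|\le2\sqrt N$ for $a<2r$, and $\sum_j\Lambda_j(y_j^{2r})=F_r$.

Put $\hat B_a=B_a$ in types I and III, where $[v,w]\ge cN^{-1}\|v\|_F$. In type II put $\hat B_a=\frac12(B_a+\Omega^{-1}B_a^\top\Omega)$. There $\Omega^{-1}G^\top\Omega=G$, so $v+w'=2G\sum_a\bc(y^a)\hat B_a$. In every type, therefore,
\[
[v,w]\ge N^{-2}\Big\|G\sum_{a<2r}\bc(y^a)\hat B_a\Big\|_F,\qquad\Tr\hat B_a=\Tr B_a .
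\]
For $r=1$ we have $\hat B_1=I$. By \eqref{eq:test0}, success in tests $0$ and $1$ gives $|F_1|\ge N^{-4}\|G\|$. For $r\ge2$, use $\|H_n\|\le N$, the disjoint supports of the $y^a$, \eqref{eq:typ} and \eqref{eq:trace}. Success in test $r$ then gives
\[
|F_r|\ge N^{-3}\|\hat B_{2r-1}\|_F\ge N^{-4}|F_{r-1}| .
\]
So under \eqref{eq:typ}, success in all tests implies $|F_k|\ge N^{-4k}\|G\|$.

\emph{Step 3: simultaneous failure.} If \eqref{eq:small} and \eqref{eq:typ} hold, every $t\in\cT$ fails some test. There are at most $(K+1)^T$ ways to assign a failed test to each $t$. Fix one, and reveal $(J_a,y^a)$ in order. Given the past, $y^a$ has the distribution in Lemma~\ref{lem:halasz} with $J=\bigcup_{b<a}J_b$. A test with a pair of size zero cannot fail. So, as long as the earlier $J_b$ satisfy \eqref{eq:typ}, the conditional probability that $i$ specified pencils all fail their test at $y^a$ is at most $CN^{-i/4}$. Multiplying over $a$ gives $CN^{-|\cT|/4}$.
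\end{proof}

\begin{proposition}\label{prop:lower}
Let $T=1/\gamma$. Suppose that almost surely, for large $N$, we have $|\det H_n^{\phi_t}|\ge e^{-N\log^2N}$ for all $t$ and all $n\le N$. Then almost surely
\[
\liminf_{N\to\infty}\ \max_{t\le T}\Big(\frac1N\log|\det H_N^{\phi_t}|-\cL(\mathsf h^{\phi_t})\Big)\ge0 .
\]
\end{proposition}

\begin{proof}
Let $s=\lfloor N^\gamma\rfloor$ and consider the levels $N-s\le n<N$. Fix a rational $\eps>0$. By Lemma~\ref{lem:step} and successive conditioning, the probability that all these levels are $\eps$-good, and that for every $t$ some $\mathcal B_{t,n}$ occurs, is at most
\begin{equation}\label{eq:sum}
Cs^TN^{-4\gamma T}\le CN^{-3\gamma T}.
\end{equation}
This is summable. By Lemma~\ref{lem:good}, almost surely for each large $N$ there is a $t$ for which none of these $\mathcal B_{t,n}$ occurs.

Fix this $t$. Since $H_{N-s}$ is invertible, induction shows that all later corners are invertible and
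\[
\log|\det H_{n+1}|\ge\log|\det H_n|+\log\|H_n^{-1}\|-6K\log N .
\]
Sum over $n$, using the hypothesis and $|\det H_N|\le N^{KN}$. We find a level $n$ with $\log\|H_n^{-1}\|\le2N\log^2N/s$. Every later corner has an inverse of norm at least $1/N$, so
\[
\log|\det H_N|\ge\log|\det H_n|-(6K+1)s\log N.
\]
Let $\varsigma_i$ be the singular values of $H_n$. For fixed $\eta\in(0,1)$, Lemma~\ref{lem:wegner} gives
\[
\sum_i\log\max(\varsigma_i,\eta)-\log|\det H_n|=\int_0^\eta\cN_n(x)\frac{\mathrm dx}x
\le CN\eta+C\log^2N\,\log^+\|H_n^{-1}\|=CN\eta+o(N).
\]
By interlacing, $H_n$ and $H_N$ have the same limiting singular value distribution. Since $\log\max(\cdot,\eta)$ is continuous and bounded below, Lemma~\ref{lem:limit} gives $\frac1N\sum_i\log\max(\varsigma_i,\eta)\ge\cL(\mathsf h^{\phi_t})-o(1)$. Let $N\to\infty$ and then $\eta\to0$.
\end{proof}

\section{The Universal Petaloid Law}\label{sec:law}

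\begin{theorem}[Universal petaloid law]\label{thm:main}
Let $P$ be admissible (Definition~\ref{def:adm}), and define $u_N$, $u$ and $\mu_{\mathsf P}$ by \eqref{eq:u}. Almost surely, $u_N\to u$ in $L^1_{\mathrm{loc}}(\C)$ and $\mu_P\to\mu_{\mathsf P}$. The limit depends on the entries only through $\E\xi_1\xi_1^*$, $\E\xi_2\xi_2^*$ and $\E\xi_1\xi_2^\top$.
\end{theorem}

\begin{proof}
Take $K$ from Lemma~\ref{lem:factor} and let $T=4^{K+2}$.

\emph{Upper bound.} The singular value distributions in Lemma~\ref{lem:limit} have bounded second moments, and $\log$ is upper semicontinuous. So \eqref{eq:factor} gives $\limsup u_N(z)\le u(z)$ almost surely, for each $z$ outside a finite set. By Fubini's theorem, almost surely this holds for almost every $z$. Also, by the arithmetic--geometric mean inequality,
\[
u_N(z)\le\log|q(z)|+\frac K2\log\frac{\|H_N^{\phi_z}\|_F^2}{KN},
\]
with $\phi_z$ as in the proof of Lemma~\ref{lem:factor}. Almost surely this is bounded above on each large circle, uniformly in $N$. By the maximum principle the $u_N$ are locally uniformly bounded above.

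\emph{Test points.} The set of points within $N^{-2}$ of a zero of some $\det P_n$, $n\le N$, has area at most $\pi dN^{-2}$. These determinants are monic. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $z$, almost surely $|\det P_n(z)|\ge N^{-2dN}$ for all large $N$ and all $n\le N$. Each factor of size $k$ in \eqref{eq:factor} has modulus at most $N^{kN}$. So there is a deterministic set $S$ of full measure such that, for $z\in S$, every $\phi\in\Phi(z)$ satisfies the lower bound assumed in Proposition~\ref{prop:lower}.

Consider a rational number $r$ and a rational disk $B$ such that $B\cap\{u>r\}$ has positive area. By the last assertion of Lemma~\ref{lem:factor}, we can successively choose $z_1,\dots,z_T\in S\cap B\cap\{u>r\}$ so that pencils from different lists $\Phi(z_t)$ are unrelated. Apply Proposition~\ref{prop:lower} to each of the finitely many choices of one pencil from each list. If $u_N(z_t)<u(z_t)-\delta$, then some factor at $z_t$ falls short of its limit by $\delta/K$. Hence almost surely
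\begin{equation}\label{eq:points}
\liminf_{N\to\infty}\max_tu_N(z_t)\ge\min_tu(z_t)>r.
\end{equation}
There are countably many pairs $(B,r)$, so we may assume this for all of them.

\emph{Conclusion.} We use the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}. A sequence of subharmonic functions on $\C$ that is locally uniformly bounded above either tends locally uniformly to $-\infty$, or has a subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic $\tilde u$. Along that subsequence the pointwise upper limit is at most $\tilde u$ everywhere, with equality almost everywhere.

Apply this to any subsequence of $u_N$. The first alternative contradicts \eqref{eq:points}. In the second, the upper bound gives $\tilde u\le u$ almost everywhere. Suppose that $\{\tilde u<u\}$ has positive area. Then so does $\{\tilde u<r<u\}$ for some rational $r$. The set $\{\tilde u<r\}$ is open, so it contains a rational disk $B$ for which $B\cap\{u>r\}$ has positive area. At the test points for $(B,r)$ we have $\limsup u_N(z_t)\le\tilde u(z_t)<r$ along the subsequence, which contradicts \eqref{eq:points}.

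Thus $u_N\to u$ in $L^1_{\mathrm{loc}}$. Taking Laplacians gives vague convergence of $\mu_P$ to $\mu_{\mathsf P}$. The convergence is weak because the limit is a probability measure.
\end{proof}

\subsection{Elliptic coefficients}
When the coefficients themselves are jointly elliptic, the limit is explicit.

\begin{corollary}[Petaloid law for arbitrary covariances]\label{cor:petal}
Let $A_0,\dots,A_{d-1}$ be jointly elliptic, and suppose that neither $\sigma_1^2$ nor $\sigma_2^2$ vanishes identically. Put
\[
g=g(z)=N\E\big(Q(z)_{12}Q(z)_{21}\big),\qquad
\sigma^2=\sigma^2(z)=\frac{\sigma_1^2(z)-\sigma_2^2(z)}{\log\sigma_1^2(z)-\log\sigma_2^2(z)},
\]
with $\sigma^2=\sigma_1^2$ where the two variances agree. Let $\mathcal E_z$ be the open ellipse, possibly empty, with foci $\pm2\sqrt g$ and semi-major axis $\sigma+|g|/\sigma$. Almost surely $\mu_P\to\frac1{2\pi d}\Delta u$, where for all but finitely many $z$,
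\[
u(z)=\begin{dcases}
\log\sigma-\frac12+\frac{\sigma^2|z|^{2d}-\Re(\bar gz^{2d})}{2(\sigma^4-|g|^2)},&z^d\in\mathcal E_z,\\
\log\Big|\frac{z^d+R}2\Big|+\frac12\Re\frac{z^d-R}{z^d+R},&z^d\notin\mathcal E_z .
\end{dcases}
\]
Here $R$ is a square root of $z^{2d}-4g$ that maximizes $|z^d+R|$.
\end{corollary}

\begin{proof}
This is case (b) of Definition~\ref{def:adm}. For fixed $z$, the limit of $Q(z)$ is the triangular elliptic operator with variances $\sigma_1^2,\sigma_2^2$ and covariance $g$. Its Brown measure is uniform on $\mathcal E_z$, or is the semicircle law on the focal segment if $|g|=\sigma^2$. See \cite[Example 5.3]{BL} for equal variances and \cite[Section 6]{BSS}, \cite{BYZ} in general. So $u(z)$ is the integral of $\log|z^d-\cdot|$ against this measure. The displayed expression is the classical value of that integral, as recorded in \cite{SZ}.
\end{proof}

When $\sigma_1=\sigma_2$ this is the measure of Shah and Zeng. Taking $d=1$ gives the following.

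\begin{corollary}[Elliptic law]\label{cor:ell}
Let $X$ be elliptic with $\E|\xi_1|^2=\E|\xi_2|^2=1$ and $\E\xi_1\xi_2=\rho$, where $|\rho|<1$. Its empirical eigenvalue distribution converges almost surely to the uniform law on the ellipse with foci $\pm2\sqrt\rho$ and semi-major axis $1+|\rho|$.
\end{corollary}

\begin{remark}
Shah and Zeng also allow couplings in which each $Q(z)$ is elliptic although the coefficients are not jointly elliptic. For these, our argument gives Corollary~\ref{cor:petal} with convergence in probability only. The local upper bound on $u_N$ follows by interpolating $Q$ at $d$ points. With $T=1$, every other probabilistic step concerns a single matrix $Q(z)$, and \eqref{eq:sum} is summable along any sufficiently sparse subsequence.
\end{remark}

\subsection{Polynomials in independent Wigner matrices}
By a Wigner matrix we mean a Hermitian matrix as in Definition~\ref{def:ell} with $h=1$ and $\E|\xi_1|^2=1$. By an i.i.d.\ matrix we mean $N^{-1/2}$ times a corner of an infinite array of independent copies of a centered complex variable of variance one.

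\begin{corollary}\label{cor:wig}
Let $p$ be any noncommutative polynomial.
\begin{enumerate}
\item If $W_1,\dots,W_h$ are independent Wigner matrices, the empirical eigenvalue distribution of $p(W_1,\dots,W_h)$ converges almost surely to the Brown measure of $p(\mathsf s_1,\dots,\mathsf s_h)$, where the $\mathsf s_a$ are free standard semicircular elements.
\item If $X_1,\dots,X_h$ are independent i.i.d.\ matrices, the same holds for $p(X_1,X_1^*,\dots,X_h,X_h^*)$, with free standard circular elements and their adjoints in the limit.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases the tuple of arguments is jointly elliptic with $\E\xi_1\xi_1^*=\E\xi_2\xi_2^*=I$, so it is nondegenerate. Its three covariance matrices agree with those of independent GUE matrices in (1), and with those of independent Ginibre matrices and their adjoints in (2). Voiculescu's asymptotic freeness theorem \cite[Theorem 5.4.2]{AGZ} identifies the limit in Lemma~\ref{lem:limit}. Now apply Theorem~\ref{thm:main} with $d=1$.
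\end{proof}

\end{document}
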